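\documentclass[a4paper]{jpconf}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\proofof}{\par\noindent\textit{Proof.} }
\newcommand{\done}{\hfill$\square$\par\medskip}
\begin{document}
\title{Finite-size law for lattice gas condensation in three dimensions at low temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the finite-size shift of the condensation transition in the three-dimensional lattice gas. For every sufficiently large inverse temperature $\beta$ and every particle number $N\ge\beta^3$, we prove an explicit formula for the transition point. Its relative error is $O(n^{-2/3}+e^{-c\beta})$, where $n$ is the droplet size. The critical parameter of Biskup, Chayes and Koteck\'y is raised by a factor $1+\frac79(8\beta^3/N)^{1/4}+\dots$, in the direction seen in multicanonical simulations.

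For $N\le e^{c\beta}$ we obtain the canonical partition function itself, up to a factor $1+O(e^{-c\beta})$. The droplet is then one of two almost cubic boxes with a plane partition removed at each corner. We also show that the Wulff constant is $3(\beta^3-2\zeta(3))^{1/3}$ up to an exponentially small error.
\end{abstract}

\section{Introduction}
A supersaturated gas in a closed volume either keeps its excess particles in the vapor or forms a droplet~\cite{BK,NH,Binder}. Biskup et al.~\cite{BCK1} reduced this competition to one parameter $\Delta$. In three dimensions they predicted that, at $\Delta_c=2^{4/3}/3\approx0.84$, a droplet appears and takes up half of the excess. They proved the two-dimensional version~\cite{BCK2}.

Zierenberg, Wiedenmann and Janke~\cite{ZWJ} tested the three-dimensional prediction with parallel multicanonical simulations at fixed particle number $N$. Condensation occurred well above $\Delta_c$ and the deviation decreased with $N$, but its form was left open. Later simulations support the leading-order scaling and treat the corrections empirically~\cite{ZJ,NZBJ,SZJ}. Here we compute the deviation from the Hamiltonian at low temperature, with error bounds that are uniform in $N$. We know of no earlier rigorous result on this correction.

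Several ingredients are known. Balancing a capillary droplet against an ideal vapor is a classical approximation~\cite{RBK,RBDR,MSE}, for which we supply error bounds. Cerf and Kenyon~\cite{CK} showed that, as $T\to0$, the corner of the Wulff crystal approaches the limit shape of plane partitions, and these serve as a microscopic model of the corner~\cite{FPS}. Almost cubic boxes underlie the ground states~\cite{AC}, and layerwise droplet growth has been seen in density functional theory~\cite{MO}. The separation of small and large contours follows~\cite{DS,BCK2}, and compression is a standard isoperimetric tool~\cite{BL}. The new step is a sharp bound on the total weight of all droplets that are not boxes with plane-partition corners.

We first count droplets. We then introduce the free energy and control the vapor. After that we state and prove the results, and close with their limitations.

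\section{Method}
We regard lattice sites as closed unit cubes, called cells. A configuration is a set $A$ of cells in a cube of volume $V=L^3$, whose exterior is empty. Let $s(A)$ be half the number of boundary faces of $A$. Since $\mathcal H=-\sum_{\langle i,j\rangle}n_in_j=s(A)-3|A|$, the canonical partition function is, up to a constant factor,
\begin{equation}
Z=\sum_{|A|=N}t^{s(A)},\qquad t=e^{-\beta}.
\end{equation}
Throughout, $\beta$ is sufficiently large. The positive constants $C$ and $c$, and those in $O(\cdot)$ and $\asymp$, are absolute and may change from line to line.

A \emph{contour} $\gamma$ is a connected component of the boundary of $A$. It is the boundary of a unique finite set $A_\gamma$. We write $s(\gamma)=s(A_\gamma)$ and $n(\gamma)=|A_\gamma|$, and $v(\gamma)\ge n(\gamma)$ for the number of cells that $\gamma$ encloses. The Loomis--Whitney inequality gives $s(A)\ge3|A|^{2/3}$ and $s(\gamma)\ge3v(\gamma)^{2/3}$. The Peierls bound says that at most $C^s$ contours with $s(\gamma)=s$ pass through a given point.

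We need three product formulas for plane partitions $\pi$ with weight $q^{|\pi|}$, where $q=e^{-h}$. The first is MacMahon's generating function~\cite{Stanley},
\begin{equation}
M(h)=\prod_{k\ge1}(1-q^k)^{-k}=\exp\sum_{j\ge1}\frac1{4j\sinh^2(jh/2)}.
\end{equation}
It shows that
\begin{equation}\label{eq:M}
\zeta(3)h^{-2}-C(1+|\ln h|)\le\ln M(h)\le\zeta(3)h^{-2},
\end{equation}
and that $|\pi|$ has mean $2\zeta(3)h^{-3}+O(h^{-1})$ and variance $O(h^{-4})$. Second, the plane partitions that fit in a cube of side $m$ have generating function $M_m=\prod_{i,j\le m}(1-q^{i+j+m-1})/(1-q^{i+j-1})$~\cite{Stanley}. Third, the weakly decreasing arrays on the complement of a Young diagram $\nu$ in the quadrant have generating function~\cite{Sagan,GY}
\begin{equation}\label{eq:hook}
M(h)\prod_{x\in\nu}\bigl(1-q^{{\rm hook}(x)}\bigr)^{-1}.
\end{equation}

Fix $\eta=10^{-5}$, $\alpha=\eta/10$ and $\theta=\eta^2$. Let $\ell$ exceed a large absolute constant, and put
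\[
m=\lceil\ell/100\rceil,\qquad W=\{n:|n-\ell^3|\le\theta\ell^3\},\qquad h_+=2(1+\alpha)\beta/\ell .
\]
The ratio $M/M_m$ is a product of factors $(1-q^k)^{-1}$ with $k>m$, each occurring at most $2k$ times. For $h\ge3\beta/(2\ell)$ it follows that
\begin{equation}\label{eq:Mm}
\partial_h^j\ln(M/M_m)=O(\ell^{2+j}t^c),\qquad j=0,1,2.
\end{equation}

In this section shapes are counted modulo translations. Let $\mathcal B$ be the set of boxes $B$ with sides in $[(1-3\eta)\ell,(1+3\eta)\ell]$ and $|B|\ge(1-2\theta)\ell^3$. A contour is \emph{regular} if $A_\gamma$ arises from some $B\in\mathcal B$ by removing, at each corner, a plane partition that fits in a cube of side $m$. In that case $s(\gamma)=s(B)$.

\begin{proposition}\label{p:main}
Let $F\ge0$ satisfy $F(n+1)\le e^{h_+}F(n)$ on $[(1-2\theta)\ell^3,(1+\theta)\ell^3]$. For each $B\in\mathcal B$, let $h_B\ge3\beta/(2\ell)$ and $F_B$ be such that $F(n)\le F_Be^{-h_B(|B|-n)}$ for all $n$. Put $U_B=t^{s(B)}F_BM(h_B)^8$. Then
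\begin{equation}\label{eq:irr}
\sum_{\substack{\gamma\ {\rm irregular}\\ n(\gamma)\in W}}t^{s(\gamma)}F(n(\gamma))
\le C\ell^3\bigl(e^{\ell^2t^c}-1\bigr)\sum_{B\in\mathcal B}U_B+e^{-c\beta\ell^2}\sum_{n\in W}t^{3n^{2/3}}F(n).
\end{equation}
\end{proposition}

\proofof Write $A=A_\gamma$ and $n=|A|$. By the Peierls bound, the contours that violate
\begin{equation}\label{eq:tight}
s(A)\le3n^{2/3}+\theta\eta\ell^2/2
\end{equation}
are covered by the last term of (\ref{eq:irr}). So assume (\ref{eq:tight}). Every lattice layer then holds at most $4\ell^2$ cells of $A$. We can thus choose three lattice planes as coordinate planes so that each of the six half-spaces holds at least $0.45\ell^3$ cells. Let $z(A)$ be the number of boundary faces on these planes, and set
\[
E(A)=s(A)-\alpha z(A)/2\le s(A).
\]
We simplify $A$ in three reversible steps and sum over the data needed to reverse them.

\emph{Compression.} Consider the half-lines of cells in direction $i$ that start at the plane $x_i=0$. On each of them, push the occupied cells towards that plane. Call a face an \emph{entry} if, moving outwards along a half-line, it leads from an empty to an occupied cell. Let $e$ be the number of entries before the compression.

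The number of faces between adjacent parallel half-lines cannot increase, because $|I\triangle I'|\ge\bigl||I|-|I'|\bigr|$. Nor can the number of faces perpendicular to direction $i$, and the number of those with $x_i\ne0$ drops by at least $e$. Hence $s$ does not increase and $E$ drops by at least $\alpha e/2$. The boundary stays connected, since the new set consists of intervals touching $x_i=0$ over an unchanged connected projection.

Mark the faces with $x_i\neq0$ that cross a half-line containing an entry. There are $j\le3e$ marks, and together with the compressed set they determine the old set. They lie on a connected surface of at most $8\ell^2$ faces within distance $C\ell^2$ of the origin, so a walk of length $C\ell^2$ from the origin visits them all. Recording the increments between successive marks shows that there are at most $8^j\binom{C\ell^2+3j}{3j}\le(C\ell^2)^{3j}/(3j)!$ sets of $j$ marks. Their total weight is at most
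\begin{equation}\label{eq:marks}
\sum_{j\ge0}t^{\alpha j/6}\frac{(C\ell^2)^{3j}}{(3j)!}\le e^{\ell^2t^c}.
\end{equation}
We compress in the three directions in turn. This preserves the volume in each octant and the earlier compressions. The result is a plane partition, based at the origin, in every octant.

\emph{Peeling.} As long as one of the six outermost layers has at most $(1-\eta)\ell^2$ cells, remove it, using a fixed order of preference. While the removed volume $y$ is below $2\theta\ell^3$, each half-space contains several layers, and an outermost layer $X$ rests entirely on the next one. If $X$ has perimeter $2p$, its removal lowers $s$ by $p$ and $E$ by at least $(1-\alpha)p$. Moreover,
\[
p\ge2|X|^{1/2}\ge2|X|/(\ell\sqrt{1-\eta}).
\]
Suppose that $y$ exceeds $\theta\ell^3$ at some stage. At the first such stage $y\le2\theta\ell^3$, and the isoperimetric inequality for the remaining set gives
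\[
s(A)-3n^{2/3}\ge\frac{2y}{\ell\sqrt{1-\eta}}-3\bigl[n^{2/3}-(n-y)^{2/3}\bigr]
\ge\frac{2y}\ell\Bigl[\frac1{\sqrt{1-\eta}}-\frac1{(1-3\theta)^{1/3}}\Bigr]>\frac{\theta\eta\ell^2}2 .
\]
This contradicts (\ref{eq:tight}), so peeling ends with $y\le\theta\ell^3$.

Restoring $X$ multiplies $t^EF$ by at most $t^{(1-\alpha)p}e^{h_+|X|}\le t^{0.3\eta p}$. Since $X$ consists of four Young diagrams of height and width at most $p$, there are at most $C^p$ choices for it. All sequences of layers, including the empty one, therefore have total weight at most $1+t^c$.

\emph{Corners.} Let $A^\circ$ be the remaining set and $B$ its bounding box. Every layer of $A^\circ$ has more than $(1-\eta)\ell^2$ cells, and $|A^\circ|\le(1+\theta)\ell^3$. The sides of $B$ are thus at most $(1+2\eta)\ell$, and consequently at least $(1-3\eta)\ell$. So $B\in\mathcal B$, and each face of $B$ is at least $0.4\ell$ from the origin.

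In each octant, $B\setminus A^\circ$ is a plane partition based at a corner of $B$. A layer of $B$ misses fewer than $6\eta\ell^2<m^2$ cells, so no missing cell has two coordinates above $m$, counted from its corner. Each corner therefore consists of a \emph{head} in $[1,m]^3$ and three disjoint \emph{arms}. Let $T$ be the total volume of all arms.

Every lattice line meets $A^\circ$ in an interval. Thus $s(B)-s(A^\circ)$ is the number of lines of $B$ that miss $A^\circ$, and each of these contains at least $0.97\ell$ cells of arms in its own direction. Each face counted by $z(A^\circ)$ borders an empty half-line with at least $\ell/3$ such cells. Hence $E(A^\circ)\ge s(B)-1.05\,T/\ell$. With $q=e^{-h_B}$ and $1.05\beta/\ell\le0.7h_B$, we get
\[
t^{E(A^\circ)}F(|A^\circ|)\le t^{s(B)}F_B\,q^{|{\rm heads}|}\,q^{T/4}.
\]

An arm in direction $i$ stands on the Young diagram $\nu^i$ formed by the head's columns of full length $m$ in that direction. For a diagram $\nu$ with row lengths $\nu_j$, put
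\[
g(k)=(2\ell)^k/k!,\qquad G(\nu)=\prod_jg(\nu_j).
\]
Each row of an arm is a partition with at most $\nu_j$ parts, and $(1-q^{k/4})^{-1}\le2\ell/k$ for $k\le m$. So the arms on $\nu$ have total weight at most $G(\nu)$. The hook lengths within a row are distinct, so by (\ref{eq:hook}) the heads with $\nu^3=\nu$ have total weight at most $q^{m|\nu|}MG(\nu)$.

By the arithmetic--geometric mean inequality and the symmetry of the three directions, the corners with a nonempty arm have total weight at most
\begin{align}
\sum_{\rm heads}q^{|{\rm head}|}\bigl[G(\nu^3)^3-1\bigr]
&\le M\sum_{\emptyset\ne\nu\subset[1,m]^2}q^{m|\nu|}G(\nu)^4
\le M\Bigl[\Bigl(\sum_{k\ge0}q^{mk/4}g(k)\Bigr)^{4m}-1\Bigr]\nonumber\\
&=M\bigl[e^{8\ell mq^{m/4}}-1\bigr]\le M\bigl[e^{\ell^2t^c}-1\bigr].\label{eq:arms}
\end{align}
The corners without arms have weight at most $M$.

Finally, $A$ is determined by $B$, the position of the origin ($C\ell^3$ choices), the eight corners, the peeled layers and the three sets of marks. If there are no arms, peeled layers or marks, then $\gamma$ is regular. Multiplying the above weights and omitting this case gives (\ref{eq:irr}).\done

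Proposition~\ref{p:main} leads to the surface free energy
\begin{equation}\label{eq:w}
w=3\bigl(\beta^3-2\zeta(3)\bigr)^{1/3}.
\end{equation}
We abbreviate $\mathcal E=\beta+\ell^2t^c$, and note that $\ln\ell\le C\mathcal E$.

\begin{proposition}\label{p:w}
Let $n=\ell^3$.
\begin{enumerate}
\item[(a)] For every integer $n\ge1$, $\ \sum_{n(\gamma)=n}t^{s(\gamma)}\le e^{-wn^{2/3}+C\mathcal E}$.
\item[(b)] Let $n$ be large and $h=\frac23wn^{-1/3}$. The regular contours with $|n(\gamma)-n|\le C(\ell^2+\ell^3t^c)$ satisfy $\sum t^{s(\gamma)}e^{h(n(\gamma)-n)}\ge e^{-wn^{2/3}-C\mathcal E}$.
\end{enumerate}
\end{proposition}

\proofof (a) For bounded $n$ the Peierls bound suffices. Otherwise take $F(k)=e^{h_+(k-n)}$ for $k\le n$ and $F(k)=0$ for $k>n$. Take $h_B=2\beta|B|^{-1/3}\le h_+$ and $F_B=e^{h_B(|B|-n)}$. By (\ref{eq:M}), $s(B)\ge3|B|^{2/3}$ and the arithmetic--geometric mean inequality,
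\[
\ln U_B\le-\bigl(4\beta^3-8\zeta(3)\bigr)h_B^{-2}-h_Bn\le-wn^{2/3}.
\]
The regular contours in $B$ contribute at most $U_B$. Each term of the last sum in (\ref{eq:irr}) is at most $t^{3n^{2/3}}$. Polynomial factors in $\ell$ are absorbed by $\mathcal E$.

(b) Use the cube of side $a=\lceil2\beta/h\rceil$, for which $ha^3-3\beta a^2\ge-4\beta^3/h^2$. By (\ref{eq:M}) and (\ref{eq:Mm}), the sum over all its regular contours has logarithm at least
\[
-(4\beta^3-8\zeta(3))h^{-2}-hn-C\mathcal E=-wn^{2/3}-C\mathcal E .
\]
Under these weights $n(\gamma)$ has mean $n+O(\ell^2+\ell^3t^c)$, because $(8\beta^3-16\zeta(3))h^{-3}=n$. Its variance is $O(\ell^4)$. Chebyshev's inequality completes the proof.\done

\section{Condensation of a lattice gas}
Let $\rho_0$ be the density of the infinite gas phase at coexistence. Put $N_0=\rho_0V$ and $\xi=\ln(N/N_0)$. As in~\cite{ZWJ}, we fix $N$ and vary $V$. We assign to a droplet of size $n$ the free energy
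\begin{equation}\label{eq:Phi}
\Phi(n)=wn^{2/3}+I(N-n),\qquad I(k)=k\ln(k/N_0)-k+N_0 .
\end{equation}
Replacing the Poisson rate $I$ by its quadratic approximation gives the theory of~\cite{BCK1}.

Define $u\in(0,1)$, $h_c$ and $\xi_c$ by
\begin{equation}\label{eq:u}
h_c=2\,\frac{-\ln(1-u)-u}{u}=\sum_{k\ge1}\frac{2u^k}{k+1},\qquad
u\,h_c^3=\frac{8w^3}{27N},\qquad \xi_c=h_c-\ln(1-u).
\end{equation}
From now on $\ell=(uN)^{1/3}=2w/(3h_c)$. Substitution shows that $\Phi'(\ell^3)=0$ and $\Phi(\ell^3)=\Phi(0)$ when $\xi=\xi_c$. We assume
\begin{equation}\label{eq:range}
N\ge\beta^3,\qquad|\xi/\xi_c-1|\le\varepsilon_0,
\end{equation}
where $\varepsilon_0$ is a small absolute constant. Then
\begin{gather*}
u<0.83,\qquad u\le h_c\le\min\{3u,\,u/(1-u)\},\qquad h_c\le\xi_c\le2.5h_c,\\
\ell\ge0.8\beta,\qquad N_0\asymp N\asymp\ell^4/\beta,\qquad\Phi(0)\le N\xi^2/2\le C\beta\ell^2 .
\end{gather*}
We also have $N-N_0\ge1.1\ell^3$, since at $\xi_c$ the ratio $(N-N_0)/\ell^3$ is $1+(1-u)(1-e^{-h_c})/u>1.11$. Let $I_+(k)=I(\max\{k,N_0\})$, and let $\Phi_+$ be (\ref{eq:Phi}) with $I_+$ in place of $I$.

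\begin{lemma}\label{l:land}
On $W$ we have $\Phi''\ge c/N$, and the minimizer $n_*$ of $\Phi$ on $W$ satisfies $|n_*-\ell^3|\le\theta\ell^3/2$. Moreover $|\Phi(n_*)-\Phi(0)|\le C\varepsilon_0\beta\ell^2$. For $n\ge(\ell/40)^3$ outside $W$,
\[
\Phi_+(n)\ge\max\{\Phi(0),\Phi(n_*)\}+c\beta\ell^2 .
\]
\end{lemma}

\proofof Consider
\[
\varphi(y)=\frac{\Phi(y\ell^3)-\Phi(0)}{w\ell^2}=y^{2/3}-\frac{2\xi}{3h_c}\,y+\frac{2}{3uh_c}\bigl[(1-uy)\ln(1-uy)+uy\bigr].
\]
The derivative $\varphi'$ is strictly convex, and $h_c\le u/(1-u)$ gives $\varphi''\ge0.4$ for $|y-1|\le\theta$. At $\xi=\xi_c$ we have $\varphi(0)=\varphi(1)=\varphi'(1)=0$. So $\varphi$ is positive on $(0,1)$ and increasing for $y>1$.

The same holds for the limit $y^{2/3}-4y/3+y^2/3$ at $u=0$. By compactness, $\varphi\ge c$ uniformly for $u\le0.83$ and $y\in[40^{-3},1.1]$ with $|y-1|\ge\theta$. Moving $\xi$ within (\ref{eq:range}) changes $\varphi$ and $\varphi'$ by $O(\varepsilon_0)$. Finally, $\Phi_+$ increases beyond $n_*$.\done

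Call a contour \emph{large} if $v(\gamma)>(\ell/40)^3$, and \emph{small} otherwise. For a family $\Gamma$ of disjoint large contours, let $s(\Gamma)$ be the sum of the $s(\gamma)$. Let $n_\Gamma$ be the volume of the set whose boundary is $\Gamma$, and let $Z_\Gamma$ be the part of $Z$ in which the large contours are exactly $\Gamma$.

We sum the small contours in a field $|h|\le12\beta/\ell\le15$ with the usual Pirogov--Sinai weights~\cite[Ch.~7]{FV},
\[
\omega_h(\gamma)=t^{s(\gamma)}e^{hn(\gamma)}Y_\gamma(-h)/Y_\gamma(h).
\]
Here $Y_\gamma(h)=\sum_Dt^{s(D)}e^{h|D|}$ runs over the sets $D\subset A_\gamma$ that do not touch $\gamma$. A small contour encloses only small contours, so
\begin{equation}\label{eq:gc}
\sum_{A\text{ with large contours }\Gamma}t^{s(A)}e^{h|A|}=t^{s(\Gamma)}e^{hn_\Gamma+\Psi_\Gamma(h)} .
\end{equation}
The factor $e^{\Psi_\Gamma}$ is the partition function of mutually disjoint small contours that avoid $\Gamma$. They have weight $\omega_{-h}$ in the set bounded by $\Gamma$, and weight $\omega_h$ elsewhere.

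We have $|\partial_h^j\ln\omega_h|\le n(\gamma)^j$ for $j=1,2$, and $|h|n(\gamma)\le\beta s(\gamma)/10$. Hence $\omega_h\le t^{0.9s(\gamma)}$. The Koteck\'y--Preiss theorem~\cite{KP} therefore expresses $\Psi_\Gamma$ as a sum over clusters that converges absolutely, together with two derivatives. An isolated particle has weight $t^3e^h$. All other clusters have total $s\ge5$ and contribute $O(t^4)$ per site. In particular $\rho_0=t^3+O(t^4)$, and $\Psi=\Psi_\emptyset$ satisfies
\begin{equation}\label{eq:Psi}
\Psi(h),\ \Psi''(h)=N_0e^h+O(N_0t),\qquad\Psi'(0)=N_0+O\bigl(L^2t^3+Ve^{-c\beta\ell^2}\bigr).
\end{equation}
The last error comes from clusters that meet the walls or contain a large contour.

The expansions of $\Psi_\Gamma$ and $\Psi$ differ in the clusters that touch $\Gamma$ and in the sign of $h$ inside. Thus
\begin{equation}\label{eq:PsiG}
|\Psi_\Gamma-\Psi|\le Ct^2\bigl(s(\Gamma)+|h|n_\Gamma\bigr),\qquad
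|\Psi_\Gamma^{(j)}-\Psi^{(j)}|\le Ct^2\bigl(s(\Gamma)+n_\Gamma\bigr)\quad(j=1,2).
\end{equation}
Equations (\ref{eq:gc})--(\ref{eq:PsiG}) hold for any $V$ and any $\ell\ge0.8\beta$. Now let $K$ be a large absolute constant. If (\ref{eq:range}) holds and $s(\Gamma)\le K\ell^2$, then $n_\Gamma\le C\ell^3$, and integration gives
\begin{equation}\label{eq:tilt}
\Psi_\Gamma(h)=\Psi(0)+N_0(e^h-1)+O(t\beta\ell^2).
\end{equation}

\begin{lemma}\label{l:vap}
Let $s(\Gamma)\le K\ell^2$ and $n=n_\Gamma$.
\begin{enumerate}
\item[(a)] $Z_\Gamma\le t^{s(\Gamma)}\exp[\Psi(0)-I_+(N-n)+C\mathcal E]$.
\item[(b)] If $\Gamma$ has at most one contour and $n\le1.01\ell^3$, then $Z_\Gamma\ge t^{s(\Gamma)}\exp[\Psi(0)-I(N-n)-C\mathcal E]$.
\item[(c)] If in addition $N\le t^{-1/2}$, then
\begin{equation}\label{eq:F}
Z_\Gamma=t^{s(\Gamma)}F(n)\bigl(1+O(t^{1/4})\bigr),\qquad F(n)=\frac{N_0^{N-n}}{(N-n)!}.
\end{equation}
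All but a fraction $O(t^{1/4})$ of $Z_\Gamma$ comes from configurations that consist of the set bounded by $\Gamma$ and isolated particles.
\end{enumerate}
\end{lemma}

\proofof Put $k=N-n$ and $h_0=\ln(\max\{k,N_0\}/N_0)\in[0,\xi]$. Part (a) follows by bounding $Z_\Gamma e^{h_0N}$ by (\ref{eq:gc}) and using (\ref{eq:tilt}). In (b) and (c) we have $k=N_0e^{h_0}\asymp N$ and $h_0\ge c\xi$.

(c) By (\ref{eq:Psi}) and (\ref{eq:PsiG}), $e^{\Psi_\Gamma(h_0)}=e^k(1+O(Nt))$. The number of ways to add $j\le1/t$ isolated particles lies between $(V-27(n+j))^j/j!$ and $V^j/j!$. Summing over these $j$ with weight $(t^3e^{h_0})^j$ already gives $e^k(1+O(Nt))$. All other configurations thus contribute at most
\[
CNt\;t^{s(\Gamma)}e^{k-h_0k}\le CN^{3/2}t\;t^{s(\Gamma)}F(n)
\]
to $Z_\Gamma$, by Stirling's formula. The term $j=k$ contributes $t^{s(\Gamma)}F(n)(1+O(Nt))$.

(b) For $N\le t^{-1/2}$ use (c) and Stirling's formula. Otherwise $\ell\ge t^{-1/8}$. Under the weights (\ref{eq:gc}), $|A|$ has variance $\Psi_\Gamma''\asymp N$, and its mean at $h_0$ is $N+O(t\ell^3)$. Since $N\xi\asymp\ell^3$, some $h\in[0,2\xi]$ gives mean $N-K'\sqrt N$, where $K'$ is a large constant. By Chebyshev's inequality, some $N'\in[N-2K'\sqrt N,N]$ then has probability at least $c/\sqrt N$.

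Write $Z_\Gamma(j)$ for the analogue of $Z_\Gamma$ with $j$ particles. From (\ref{eq:tilt}) and $N_0(e^h-1)-hk\ge-I(k)$, we obtain the claimed bound for $Z_\Gamma(N')$. Inserting one isolated particle shows, for $j<N$, that
\[
Z_\Gamma(j+1)\ge\frac{t^3(V-27j)}{j+1}Z_\Gamma(j)\ge e^{-\xi-Ct}Z_\Gamma(j).
\]
Passing from $N'$ to $N$ therefore costs at most $C\sqrt N(\xi+t)\le\ell^2t^c$ in the exponent.\done

\section{Results}
We call a configuration a \emph{gas} if it has no large contour. We call it a \emph{droplet} if it has exactly one large contour and $n_D=n(\gamma)$ lies in $W$.

\begin{theorem}\label{t:1}
There are absolute constants $\beta_0,\varepsilon_0,c,C>0$ such that the following holds for $\beta\ge\beta_0$ and all $N,V$ satisfying (\ref{eq:range}). With probability at least $1-e^{-c\beta\ell^2}$ the configuration is a gas or a droplet, and
\begin{equation}\label{eq:odds}
\ln\frac{\Pr({\rm droplet})}{\Pr({\rm gas})}=\Phi(0)-\Phi(n_*)+O(\beta+\ell^2e^{-c\beta}).
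\end{equation}
The droplet probability passes from below $t$ to above $1-2t$ within the window
\begin{equation}\label{eq:window}
|\xi/\xi_c-1|\le C(\ell^{-2}+e^{-c\beta}).
\end{equation}
Given a droplet, $|n_D/n_*-1|\le C(\ell^{-1}+e^{-c\beta})$ with probability at least $1-t$.
\end{theorem}

\proofof Lemma~\ref{l:vap} gives $\ln Z_\emptyset=\Psi(0)-\Phi(0)+O(\mathcal E)$. Let $Z_D$ be the weight of the droplets with $s(\gamma)\le K\ell^2$. Proposition~\ref{p:w}(a), Lemma~\ref{l:vap}(a) and $\ln V\le C\mathcal E$ bound the part of $Z_D$ with $n_D=n$ by
\begin{equation}\label{eq:size}
\exp[\Psi(0)-\Phi(n)+C\mathcal E].
\end{equation}
For a lower bound, apply Proposition~\ref{p:w}(b) at $n_*$. Its field $h=\frac23wn_*^{-1/3}$ equals $I'(N-n_*)$. For the contours occurring there, Taylor's formula gives
\[
I(N-n)\le I(N-n_*)-h(n-n_*)+C\mathcal E,
\]
because $(\ell^2+\ell^3t^c)^2/N\le C\mathcal E$. With Lemma~\ref{l:vap}(b) we conclude that $\ln Z_D=\Psi(0)-\Phi(n_*)+O(\mathcal E)$.

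It remains to discard the other families $\Gamma$. At $h=0$ we have $\Psi_\Gamma\le\Psi$. So those with $s(\Gamma)>K\ell^2$ have total weight at most
\begin{equation}\label{eq:long}
e^{\Psi(0)}\,t^{K\ell^2/2}\exp\sum_{\gamma\ {\rm large}}t^{s(\gamma)/2}\le3e^{\Psi(0)}t^{K\ell^2/2}.
\end{equation}
The remaining families have a bounded number $j$ of contours. Put $v_i=\max\{n(\gamma_i),(\ell/40)^3\}$ and $v=\sum_iv_i\ge n_\Gamma$. By the Peierls bound and Lemma~\ref{l:vap}(a), the total weight for given $v_1,\dots,v_j$ is at most
\[
\exp\Bigl[\Psi(0)-w\sum_iv_i^{2/3}-I_+(N-v)+C\ell^2\Bigr].
\]
If $j\ge2$, then $\sum_iv_i^{2/3}\ge v^{2/3}+c\ell^2$. If $j=1$ and the configuration is not a droplet, then $v\notin W$. Choose $K$ large, then $\varepsilon_0$ small, then $\beta_0$ large. Lemma~\ref{l:land} shows that all discarded weights sum to at most $e^{-c\beta\ell^2}\min\{Z_\emptyset,Z_D\}$. This proves the first claim and (\ref{eq:odds}).

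At fixed $N$, the function $\Phi(0)-\Phi(n_*)$ vanishes at $\xi_c$ and has $\xi$-derivative $n_*$. Since $n_*\xi_c\asymp\beta\ell^2$, we obtain (\ref{eq:window}). The last claim follows from (\ref{eq:size}) and $\Phi''\ge c/N$.\done

To express this in terms of $\Delta$ we need $\tau_W$, the surface free energy of the Wulff droplet of unit volume. In~\cite{ZWJ} it was approximated by that of a cube.

\begin{theorem}\label{t:2}
As $\beta\to\infty$, $\ \beta\tau_W=3(\beta^3-2\zeta(3))^{1/3}+O(e^{-c\beta})$.
\end{theorem}

\proofof In this proof only, fix a large $\beta$, let $\ell^3=aV$ with $a>0$ small, and let $L\to\infty$. Give every set $A$ the weight $t^{s(A)}$. The Wulff theorem~\cite{Bodineau,CP} states that the event $|A|\ge N_0+(1-2\rho_0)\ell^3$ has probability $\exp[-\beta\tau_W\ell^2+o(\ell^2)]$. The normalizing sum is $e^{\Psi(0)}(1+o(1))$.

By (\ref{eq:long}) we may assume $s(\Gamma)\le K\ell^2$. Put $v=\sum_{\gamma\in\Gamma}n(\gamma)$. We use Proposition~\ref{p:w}(a) and the exponential Chebyshev inequality in (\ref{eq:gc}), with $h=w/\ell$ if $v<\ell^3$ and $h=0$ otherwise. By (\ref{eq:Psi}) and (\ref{eq:PsiG}), the probability is at most
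\[
\max_v\exp\bigl[-wv^{2/3}-(w/\ell)(\ell^3-v)_++\ell^2t^c\bigr]=e^{-w\ell^2+\ell^2t^c}.
\]

Conversely, apply Proposition~\ref{p:w}(b) at $n=(1+t^{c'})\ell^3$ with $c'>0$ small. This gives contours with $n(\gamma)\ge(1+t)\ell^3$. By (\ref{eq:PsiG}), the probability that $\Gamma$ is one of them is at least $e^{-w\ell^2-\ell^2t^c}$. Given such a contour, $|A|$ has mean $N_0+n(\gamma)+O(t^2\ell^3)$ and variance $O(V)$. The event then has conditional probability tending to one.\done

The variables of~\cite{BCK1,ZWJ} are
\[
\Delta=\frac{(1-2\rho_0)^{2/3}(N-N_0)^{4/3}}{2\kappa\beta\tau_WV},\qquad\lambda=\frac{(1-2\rho_0)n_D}{N-N_0},
\]
where $\kappa$ is the variance of the particle number per site in the gas phase at coexistence. The cluster expansion gives $\kappa=\rho_0(1+O(t))$. Substituting (\ref{eq:u}) and using Theorems~\ref{t:1} and~\ref{t:2} yields the finite-size law.

\begin{corollary}
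For $\beta\ge\beta_0$ and every $N\ge\beta^3$, condensation takes place at
\begin{align}
\Delta_c(N)&=\frac{(1-e^{-\xi_c})^{4/3}e^{\xi_c}}{3h_cu^{1/3}}\,\bigl[1+O(\ell^{-2}+e^{-c\beta})\bigr],\label{eq:Dc}\\
\lambda_c(N)&=\frac u{1-e^{-\xi_c}}\,\bigl[1+O(\ell^{-1}+e^{-c\beta})\bigr].
\end{align}
The whole crossover (\ref{eq:window}) lies within the error term of (\ref{eq:Dc}).
\end{corollary}

Put $y=(8w^3/27N)^{1/4}$. Then $u=y+O(y^2)$, $h_c=u+\frac23u^2+\dots$ and $\xi_c=2u+\frac76u^2+\dots$, so that
\begin{equation}
\frac{\Delta_c(N)}{\Delta_c}=1+\frac79\,y+O(y^2+e^{-c\beta}),\qquad
\lambda_c(N)=\frac12+\frac5{24}\,y+O(y^2+y/\beta+e^{-c\beta}).
\end{equation}
The sign of the shift does not rely on this expansion. Divide the main term of (\ref{eq:Dc}) by $\Delta_c$ and take the cube. The result is
\[
\frac{(2\sinh(\xi_c/2))^4e^{\xi_c}}{16h_c^3u}\ge\frac{(h_c+u)^4e^{h_c}}{16h_c^3u(1-u)}\ge\frac{u\,e^{h_c}}{h_c(1-u)}\ge e^{h_c}.
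\]
As $\ell^{-2}=O(h_c^2/\beta^2)$, this proves $\Delta_c(N)>\Delta_c$ for $\beta^3\le N\le e^{c\beta}$. Condensation thus requires a higher density than the leading-order theory predicts, and the deviation decays only like $N^{-1/4}$.

In this range of $N$ we can also remove the error term from the exponent. Let $p_8(k)$ be the coefficient of $q^k$ in $M^8$. A box is a \emph{quasi-cube} if its sides differ by at most one.

\begin{theorem}\label{t:3}
There is $c_0>0$ such that, for $\beta\ge\beta_0$, $N\le e^{c_0\beta}$ and under (\ref{eq:range}),
\begin{equation}\label{eq:exact}
Z=\bigl(1+O(e^{-c\beta})\bigr)\Biggl[\frac{N_0^N}{N!}+V\sum_{\substack{B\in\mathcal B\\ \text{\rm quasi-cube}}}e^{-\beta s(B)}\sum_{k\ge0}p_8(k)\frac{N_0^{N-|B|+k}}{(N-|B|+k)!}\Biggr].
\end{equation}
Up to rotations, two consecutive quasi-cubes suffice in the sum. With probability $1-O(e^{-c\beta})$, the configuration consists of isolated particles and at most one such quasi-cube, with a plane partition removed at each corner.
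\end{theorem}

\proofof Take $F$ from (\ref{eq:F}), with $F(n)=0$ for $n>N$. On the interval in Proposition~\ref{p:main},
\[
\ln\frac{F(n+1)}{F(n)}=\ln\frac{N-n}{N_0}\le(1+12\theta+2.5\varepsilon_0)h_c\le h_+ .
\]
Also $F(n)\le\exp[N_0e^h-h(N-n)]$ for all $n$ and $h$. For $|b/\ell^3-1|\le10\eta$ define
\[
f(b)=\min_{h>0}\bigl[N_0e^h-h(N-b)+8\ln M(h)\bigr].
\]
Let $R$ have law proportional to $p_8(k)e^{-hk}$. The minimizer $h_b$ solves $N_0e^h-\langle R\rangle=N-b$.

At $h=(1\pm0.2)h_c$, the difference $N_0e^h-(N-\ell^3)$ has sign $\pm$ and modulus at least $0.02\ell^3$, whereas $\langle R\rangle\le C\ell^3/\beta^3$. Hence
\[
1.5\beta/\ell\le f'(b)=h_b\le2.4\beta/\ell,\qquad f''(b)=-1/(\mu+{\rm Var}R),
\]
where $\mu=N_0e^{h_b}\asymp N$ and ${\rm Var}R\le CN/\beta^3$. Proposition~\ref{p:main} therefore applies with $U_B=t^{s(B)}e^{f(|B|)}$.

Let $S_B$ be the term of $B$ in (\ref{eq:exact}), without the factor $V$. Then $S_B=U_B\Pr(X-R=N-|B|)$, where $X$ is an independent Poisson variable with mean $\mu$. The mean of $X-R$ is $N-|B|$, so Chebyshev's inequality and Stirling's formula give
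\begin{equation}\label{eq:SU}
cN^{-1/2}U_B\le S_B\le U_B .
\end{equation}
By (\ref{eq:Mm}), corners that do not fit in the cube of side $m$ contribute $O(\ell^2t^c)U_B$ to $S_B$.

The first term of (\ref{eq:irr}) is $O(\ell^5t^c)\sum_BU_B$. Its second term, multiplied by $V$, is at most $e^{-c\beta\ell^2}Z_D$, by the lower bound on $Z_D$ in the proof of Theorem~\ref{t:1}. Each box has $V(1+O(t))$ positions. We choose $c_0$ so small that the powers of $N$ and $\ell$ occurring here and below are absorbed by $t^c$. Lemma~\ref{l:vap}(c) and the proof of Theorem~\ref{t:1} then give (\ref{eq:exact}) and the description of the configurations, so far with all $B\in\mathcal B$.

Suppose that $B$ has sides with $d=a_1-a_2-1\ge1$. The box with sides $(a_1-1,a_2+1,a_3)$ is also in $\mathcal B$. Passing to it raises $s$ by $d$ and the volume by $da_3$, so $\ln U$ increases by at least $0.4\beta$. By (\ref{eq:SU}), only quasi-cubes matter.

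Order the quasi-cubes by the sum of their sides. Successive volumes differ by at least $0.99\ell^2$. The second differences of $(s,|B|)$ are either $(0,0)$ or $(1,a)$ with $a\le1.01\ell$. Furthermore,
\[
\mu+{\rm Var}R\le1.02(N-\ell^3),\qquad\frac{\ell^4}{N-\ell^3}=\frac{\ell u}{1-u}\ge\ell h_c\ge1.93\beta .
\]
The second difference of $\ln U$ is thus at most $1.43\beta-1.85\beta<-0.4\beta$. Apart from the largest term and its larger neighbor, every $U_B$ is at most $t^{0.2}\max U$. A last use of (\ref{eq:SU}) finishes the proof.\done

\section{Conclusion}
We have determined the three-dimensional condensation point at low temperature for all $N\ge\beta^3$, without fitted parameters. The Poisson statistics of the vapor delays condensation by a relative amount of order $(\beta^3/N)^{1/4}$. The rounded corners lower the surface free energy from that of a cube to (\ref{eq:w}). For $N\le e^{c_0\beta}$, eq.~(\ref{eq:exact}) gives the weights of gas and droplet throughout the transition, so that they need not be sampled.

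The results have two limitations. The threshold $\beta_0$ is large and we have not estimated it, so the temperature $\beta=2$ simulated in~\cite{ZWJ} is not covered by the proofs. The agreement with that work concerns the sign of the shift and its slow decay. Moreover, at fixed $\beta$ the error $e^{-c\beta}$ persists as $N\to\infty$. The formulas remain valid there, but they resolve the $N^{-1/4}$ term only for $N$ up to an exponential in $\beta$.

\end{document}
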